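\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ess}{Ess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Coarse embeddings in equal rank]{Coarse embeddings of symmetric spaces and buildings: splitting and rigidity in equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen proved that a quasi-isometric embedding between symmetric spaces or Euclidean buildings of equal rank is close to a product map. We prove this for coarse embeddings, and even for regular maps, when the target has at most exponential growth. The factors of the target may be arbitrary CAT(0) spaces, hyperbolic spaces or mapping class groups. We also extend the rigidity theorem of Fisher and Whyte to coarse embeddings. In particular, a coarse embedding between symmetric spaces with the same Weyl pattern and no rank one factors is close to a totally geodesic embedding.
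\end{abstract}
\maketitle

\section{Introduction}

Inclusions of finitely generated subgroups are coarse embeddings, but they can be badly distorted. Such a map induces only a Lipschitz map of asymptotic cones, which may collapse whole flats, so the usual proofs of higher rank rigidity do not apply to it. We show that their conclusions survive in equal rank. We begin with the maps to be considered.

\begin{definition}
Let $f:X\to Y$ be a map of metric spaces with $d(f(x),f(x'))\le Ld(x,x')+L$ for all $x,x'$. We call $f$
\begin{enumerate}
\item a \emph{coarse embedding} if, for each $r$, the preimages of balls of radius $r$ have uniformly bounded diameter;
\item \emph{regular} if, for each $r$, there is $N$ such that the preimage of any ball of radius $r$ is covered by $N$ balls of radius $N$;
\item \emph{$L$-non-collapsing} if, for each $r\ge0$, the preimage of any ball of radius $r$ is covered by at most $2^{L(r+1)}$ balls of radius $L(r+1)$.
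\end{enumerate}
\end{definition}

Every quasi-isometric embedding is non-collapsing for some $L$. So is a composition of non-collapsing maps, with a controlled constant. Say that $Y$ has \emph{at most exponential growth} if, for some $R$, each ball of radius $r$ is covered by $2^{R(r+1)}$ balls of radius $R$. This holds for finitely generated groups and for proper cocompact geodesic spaces. Every regular map into such a space, and hence every coarse embedding, is non-collapsing.

Throughout, symmetric spaces are of non-compact type. Euclidean buildings are as in \cite{KL}, thick, with cocompact affine Weyl group and no Euclidean factor. A flat in either is a maximal flat. Our targets are more general.

\begin{definition}
An unbounded metric space is \emph{admissible} if each of its asymptotic cones, with arbitrary base points, is bi-Lipschitz equivalent to a CAT(0) space. Its \emph{rank} is the supremum of the covering dimensions of compact subsets of its asymptotic cones.
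\end{definition}

The rank is at least one, since some cone contains an arc. Unbounded CAT(0) spaces are admissible. For symmetric spaces, Euclidean buildings and proper cocompact CAT(0) spaces, the rank is the largest dimension of an isometrically embedded Euclidean space \cite{KL,Kl}. Unbounded geodesic hyperbolic spaces are admissible of rank one. Infinite mapping class groups are admissible \cite{Bo1}, and their rank is the largest rank of a free abelian subgroup \cite{BM}. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a product of irreducible symmetric spaces and Euclidean buildings. Let $Y=Y_1\times\dots\times Y_m$, where the $Y_j$ are admissible and $\sum_j\rank Y_j=\rank X$. Let $f:X\to Y$ be $L$-non-collapsing. Then the irreducible factors of $X$ can be grouped as $X=X_1'\times\dots\times X_m'$, and there are maps $\bar f_j:X_j'\to Y_j$, such that
\begin{enumerate}
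\item $\rank X_j'=\rank Y_j$;
\item $\bar f_j$ is non-collapsing, and it is regular, a coarse embedding or a quasi-isometric embedding whenever $f$ is;
\item $f$ is within distance $D(L,X,Y)$ of $\bar f_1\times\dots\times\bar f_m$.
\end{enumerate}
In particular, if $Y$ has at most exponential growth, this holds for every coarse embedding and every regular map.
\end{theorem}

The case where $f$ is a quasi-isometric embedding and the $Y_j$ are symmetric spaces or buildings is Nguyen's theorem \cite[Theorem 1.2]{Ng}. One consequence of the general case is that $\mathrm{SL}(3,\RR)/\mathrm{SO}(3)$ has no coarse embedding into a product of two hyperbolic groups.

The proof reduces to a statement about a single copy of $\RR^n$, in which nothing is assumed about the target except its dimension.

\begin{definition}
A map $\psi:\RR^n\to Z$ \emph{branches} along an affine hyperplane $W$ if there is a continuous $h:W\times[0,\infty)\to Z$ with $h(w,0)=\psi(w)$, and $h(w,s)\notin\psi(\RR^n)$ for $s>0$.
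\end{definition}

\begin{theorem}\label{flat}
Let $Z_1,\dots,Z_m$ be metric spaces such that compact subsets of $Z_j$ have dimension at most $n_j$, where $n_j\ge1$ and $\sum n_j=n$. Let $\psi:\RR^n\to\prod Z_j$ be a bi-Lipschitz embedding which branches along every hyperplane $\{x_i=t\}$. Then there is $\sigma:\{1,\dots,n\}\to\{1,\dots,m\}$ with $|\sigma^{-1}(j)|=n_j$ such that each component $\psi_j$ depends only on the coordinates in $\sigma^{-1}(j)$.
\end{theorem}

The method also applies to domains with no curvature assumption.

\begin{theorem}\label{groups}
Theorem \ref{main} also holds for $X=X_1\times\dots\times X_n$, where the $X_i$ are connected non-amenable graphs of bounded degree, each counted as an irreducible factor of rank one.
\end{theorem}

Thus a coarse embedding of a product of $n$ finitely generated non-amenable groups into a product of $n$ infinite hyperbolic groups is close to a product map, up to a permutation of the factors.

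We next turn to the factor maps. The \emph{Weyl pattern} of a symmetric space or building is the set of reflection hyperplanes of its finite Weyl group. A \emph{pattern embedding} is a linear isomorphism of model flats which sends each hyperplane of one pattern to a hyperplane of the other.

\begin{theorem}\label{rigid}
Let $X$ be an irreducible symmetric space, or the Bruhat--Tits building of a simple group over a non-archimedean local field, of rank $n\ge2$. Let $Y$ be an irreducible symmetric space or Euclidean building of rank $n$. Suppose that all pattern embeddings from $X$ to $Y$ are conformal. Then every non-collapsing map $X\to Y$ is a quasi-isometric embedding, and is at bounded distance from a totally geodesic embedding. If there is no pattern embedding, there is no non-collapsing map.
\end{theorem}

What we prove is that the map is a quasi-isometric embedding. The other two assertions are known for quasi-isometric embeddings, by Fisher and Whyte \cite[Theorem 1.8]{FW}. For example, $\mathrm{Sp}(4,\RR)/\mathrm U(2)$ does not coarsely embed in $\mathrm{SL}(3,\mathbb C)/\mathrm{SU}(3)$, although neither rank nor dimension prevents it.

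\begin{corollary}\label{sametype}
Let $X$ be a product of spaces as in the domain of Theorem \ref{rigid}, and let $Y$ be a product of irreducible symmetric spaces and Euclidean buildings. Suppose that the factors of $X$ and of $Y$ have the same Weyl patterns, counted with multiplicity. Then, up to a permutation of the factors, every non-collapsing map $X\to Y$ is at bounded distance from a product of totally geodesic embeddings.
\end{corollary}

Theorem \ref{main} needs no hypothesis on patterns. We do not know whether undistortion does.

\begin{question}
Is every coarse embedding between irreducible symmetric spaces of the same rank $n\ge2$ quasi-isometric, even when non-conformal pattern embeddings exist?
\end{question}

We now describe earlier work. Splitting theorems for quasi-isometries are due to Kleiner--Leeb \cite{KL}, Eskin--Farb \cite{EF} and Kapovich--Kleiner--Leeb \cite{KKL}. For quasi-isometric embeddings, Bowditch \cite{Bo2} treated products of hyperbolic spaces, Fisher--Whyte \cite{FW} irreducible symmetric spaces and buildings, and Nguyen \cite{Ng} reducible ones. Bader, Bensaid and Petyt \cite{BBP} recently studied branching quasiflats in cube complexes. Their Theorem A.8 treats quasi-isometric embeddings in the setting of Corollary \ref{sametype}.

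For coarse embeddings, the closest results known to us are obstructions. Bensaid \cite{Be}, following a strategy of Gromov, proved that rank is monotone under coarse embeddings of symmetric spaces and buildings. Hagen and Sisto \cite{HaS} produced bi-Lipschitz flats in asymptotic cones from coarse embeddings of products of trees into hierarchically hyperbolic spaces. Both use the fact that growth forces many directions to be undistorted, as do Hume and Sisto \cite{HuS}. Our random flats develop that idea. We also borrow support sets from \cite{KL}, the passage from sublinear to bounded error from \cite{KKL}, and embedded products of trees from Fisher--Whyte \cite{FW} and Bensaid--Nguyen \cite{BN}.

Section \ref{s:flat} proves Theorem \ref{flat}. Section \ref{s:trees} applies it to random flats in a product of trees. Section \ref{s:main} deduces Theorems \ref{main} and \ref{groups}, and Section \ref{s:rigid} proves Theorem \ref{rigid} and its corollary. The last section has examples showing that the hypotheses of Theorem \ref{main} are needed.

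\section{Branching embeddings of Euclidean space}\label{s:flat}

The idea behind Theorem \ref{flat} is that, by the K\"unneth formula, a top-dimensional cycle in a product is locally supported on a finite union of product sets. Branching gives the same property for images of hyperplanes. It follows that coordinate lines can change factors only along a set of codimension two, which is too small to allow any change.

We use the following facts about the dimension of non-empty separable metric spaces \cite{HW,Hu}. We have $\dim(A\times A')\le\dim A+\dim A'$, with equality if $A$ is compact and $A'$ is a cube. A countable union of closed sets of dimension at most $k$ has dimension at most $k$. A subset of $\RR^n$ has dimension $n$ exactly when it has interior. A set of dimension at most $n-2$ does not separate a connected open subset of $\RR^n$.

Cohomology is Alexander--Spanier cohomology with coefficients in $\ZZ/2$; see \cite{Br}. For $V$ open in a compact metric space $K$ we have $H^k(K,K\setminus V)=H^k_c(V)$, and this group vanishes for $k>\dim K$.

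\begin{definition}
Let $B$ be a closed $n$-ball, $K$ a compact metric space of dimension at most $n$, and $\theta:B\to K$ a continuous map. A point $y\in K\setminus\theta(\partial B)$ is \emph{essential} if
\[\theta^*:H^n(K,K\setminus V)\to H^n(B,\partial B)\]
is non-zero for every open neighborhood $V$ of $y$ disjoint from $\theta(\partial B)$.
\end{definition}

It suffices to test arbitrarily small $V$. The set $\Ess(\theta)$ of essential points is contained in $\theta(B)$ and is closed in $K\setminus\theta(\partial B)$.

\begin{lemma}\label{essential}
If $y\in\theta(B)\setminus\theta(\partial B)$ and $\theta$ is injective on the preimage of a neighborhood of $y$, then $y$ is essential.
\end{lemma}

\begin{proof}
For small $V$, the map $\theta$ embeds $O=\theta^{-1}(V)$ as a closed subset of $V$. Since $H_c^{n+1}(V\setminus\theta(O))=0$, the map $H^n_c(V)\to H_c^n(O)$ is onto. Since $O$ is a non-empty open subset of the interior of $B$, the map $H^n_c(O)\to H^n(B,\partial B)=\ZZ/2$ is onto.
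\end{proof}

A subset $A$ of a product $Z_1\times Z_2$ is \emph{rectangular at $p$} if it agrees near $p$ with a finite union of products of closed sets. This property passes to finite intersections. Discarding the products which do not contain $p=(c,d)$, we see that
\begin{equation}\label{exchange}
(c',d')\in A\text{ sufficiently close to }p\quad\Longrightarrow\quad (c',d)\in A\text{ and }(c,d')\in A.
\end{equation}

\begin{lemma}\label{rectangular}
Let $K=K_1\times K_2$, with $\dim K_j\le n_j$ and $n_1+n_2=n$. Then $\Ess(\theta)$ is rectangular at every $p=(p_1,p_2)\notin\theta(\partial B)$.
\end{lemma}

\begin{proof}
The two compact sets $\partial B\cap\theta_j^{-1}(p_j)$ are disjoint. Triangulate $\partial B$ so that no closed simplex meets both, and let $P_j$ be the union of the closed simplices missing $\theta_j^{-1}(p_j)$. Then $P_1\cup P_2=\partial B$, the set $U_j=K_j\setminus\theta_j(P_j)$ is an open neighborhood of $p_j$, and $H^{n_j}(B,P_j)$ is finite.

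For $y\in U_j$, consider the images of
\[\theta_j^*:H^{n_j}(K_j,K_j\setminus V)\to H^{n_j}(B,P_j)\]
as $V\subset U_j$ runs over the open neighborhoods of $y$. They decrease with $V$, so they stabilize to their intersection $M_j(y)$. For each class $u$, the set $C_j(u)=\{y\in U_j:u\in M_j(y)\}$ is closed in $U_j$, because an open neighborhood of a limit point is a neighborhood of some point of $C_j(u)$.

By the K\"unneth formula and the dimension bounds,
\[H_c^n(V_1\times V_2)=H_c^{n_1}(V_1)\otimes H_c^{n_2}(V_2).\]
Moreover $\theta^*(a\times b)=\theta_1^*a\smile\theta_2^*b$ in $H^n(B,\partial B)$. Therefore
\[\Ess(\theta)\cap(U_1\times U_2)=\bigcup_{u\smile v\ne0}C_1(u)\times C_2(v),\]
and this union is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
The case $m=1$ is trivial. It suffices to treat $m=2$, since that case can be applied to $Z_j\times\prod_{l\ne j}Z_l$ for each $j$. Put $Q=\psi(\RR^n)$. All lines, hyperplanes and boxes below are parallel to the coordinate axes. A segment is \emph{horizontal} if $\psi_2$ is constant on it, and \emph{vertical} if $\psi_1$ is. No non-degenerate segment is both.

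\emph{Step 1: $Q$ and the images of closed half-spaces are rectangular at each $p=\psi(x)$.}
Let $B$ be a ball centered at $x$. For a map $\theta$ on $B$ we take $K_j=\theta_j(B)$. By Lemma \ref{essential}, $Q$ agrees with $\Ess(\psi|_B)$ near $p$, so Lemma \ref{rectangular} applies.

For a half-space $H$, we need only consider $x\in\partial H$. Define $\theta$ to be $\psi$ on $B\cap H$, and the branching map $h$ on the other half of $B$. Then $p\notin\theta(\partial B)$ and $\theta(B)\cap Q\subset\psi(H)$. Images of interior points of $B\cap H$ are essential by Lemma \ref{essential}. As $\Ess(\theta)$ is closed near $p$, the set $\psi(H)$ agrees with $\Ess(\theta)\cap Q$ near $p$. This proves the claim. Taking intersections, images of hyperplanes and of rays are rectangular too.

\emph{Step 2: corners.}
Every ray has an initial segment which is horizontal or vertical. Indeed, write its image as $(c(t),d(t))$, $t\ge0$. By \eqref{exchange}, the path $(c(t),d(0))$, $0\le t\le\eps$, lies in the image of the ray. If this path is constant, the ray starts vertically. Otherwise it covers the image of an initial segment, which is then horizontal.

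Call $x$ a \emph{corner} if, for some signed coordinate vector $e$ and all small $s,t\ge0$,
\[\psi(x+se)=(c(s),d),\qquad \psi(x-te)=(c,d(t)),\]
where $\psi(x)=(c,d)$. We claim that
\begin{equation}\label{corner}
\text{at a corner, }(c(s),d(t))\notin Q\text{ for some arbitrarily small }s,t.
\end{equation}
Otherwise $u(s,t)=\langle\psi^{-1}(c(s),d(t))-x,e\rangle$ is defined and continuous for small $s,t$. Since $u(\eps,0)=\eps$ and $u(0,\eps)=-\eps$, it vanishes at a point with $s+t=\eps$ and $s>0$. Then $(c(s),d(t))\in\psi(x+e^\perp)$. For small $\eps$, \eqref{exchange} gives $\psi(x+se)\in\psi(x+e^\perp)$, which is absurd. (A transverse wall is used in a similar way for rank one subflats in \cite[Section 3]{Ng}.)

In an open box without corners, every segment is horizontal or vertical. Both conditions are closed, so parallel segments have the same type. Let $I$ be the set of horizontal directions. On the box, $\psi$ is the product of an embedding of an $|I|$-dimensional box in $Z_1$ and an embedding of an $(n-|I|)$-dimensional box in $Z_2$. Hence $|I|=n_1$.

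\emph{Step 3: corners lie locally in a closed set of dimension at most $n-2$.}
Given a point of $Q$, choose an open neighborhood $U=U_1\times U_2$ such that $Q\cap U$ is a finite union of sets $C_a\times D_a$, with $C_a$ closed in $U_1$ and $D_a$ closed in $U_2$. Discard the products with empty interior in $Q$. The others still cover $Q\cap U$, as their union is closed and dense. By \eqref{corner}, the interior of $\psi^{-1}(C_a\times D_a)$ has no corners. So $C_a$ contains a topological $n_1$-cube and $D_a$ contains a topological $n_2$-cube $\Delta_a$. Both $C_a$ and $D_a$ are $\sigma$-compact.

With closures taken in $U_1$, put
\[N_1=\bigcup_{a,b}\bigl(C_b\cap\overline{C_a\setminus C_b}\bigr).\]
The term indexed by $a,b$ is closed and nowhere dense in $C_a$. Suppose it contained a compact set $S$ of dimension $n_1$. Then $S\times\Delta_a\subset Q$ would have dimension $n$. It would have interior in $Q$, hence in $C_a\times\Delta_a$, and so $S$ would have interior in $C_a$. Thus $\dim N_1\le n_1-1$. Define $N_2$ in the same way from the $D_a$. Then $\Sigma=\psi^{-1}(N_1\times N_2)$ is closed in $\psi^{-1}(U)$ and has dimension at most $n-2$.

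Consider a corner in $\psi^{-1}(U)$, and suppose that $c\notin N_1$. For small $s$, the point $c(s)$ lies in some $C_a$, and hence in every $C_b$ containing $c$. For small $t$, the point $(c,d(t))$ lies in some $C_b\times D_b$. So $(c(s),d(t))\in Q$, contrary to \eqref{corner}. Thus $c\in N_1$, and likewise $d\in N_2$. The corner lies in $\Sigma$.

\emph{Step 4: conclusion.}
Let $O\subset\psi^{-1}(U)$ be an open box. The set $I$ of Step 2 is locally constant on the connected set $O\setminus\Sigma$, so it is constant. Suppose that a segment in $O$ with direction $i\in I$ is not horizontal. Then neither are its small translates. By Step 2, each of them contains a non-degenerate vertical subsegment, which must lie in $\Sigma$. We may take the $i$-th coordinates of its endpoints to be rational. By Baire's theorem and the closedness of $\Sigma$, one pair of endpoints gives segments in $\Sigma$ on an open set of parallel lines. Then $\Sigma$ has interior, a contradiction.

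So all directions in $I$ are horizontal throughout $O$, and similarly the others are vertical. Every point lies in such a box, and $\RR^n$ is connected. The theorem follows.
\end{proof}

\section{Decomposition of maps from products of trees}\label{s:trees}

Let $T$ be the vertex set of the $3$-regular tree. In this section products carry the $\ell^1$ metric. Let $Y=\prod_{j=1}^m Y_j$, with $Y_j$ admissible of rank $n_j$ and $\sum n_j=n$. An \emph{assignment} is a map $\sigma:\{1,\dots,n\}\to\{1,\dots,m\}$ with $|\sigma^{-1}(j)|=n_j$. Note that two assignments which agree at all indices but possibly one are equal.

\begin{theorem}\label{trees}
There is $D=D(L,Y)$ with the following property. For every $L$-non-collapsing $f:T^n\to Y$ there is an assignment $\sigma$ such that $d(f_j(u),f_j(u'))\le D$ whenever $u$ and $u'$ agree in the coordinates of $\sigma^{-1}(j)$.
\end{theorem}

An $L$-non-collapsing map on $T^q$, $q\le n$, is $2L$-Lipschitz. For some $M=M(L,n)$ it satisfies
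\begin{equation}\label{count}
\#f^{-1}(B(y,r))\le2^{M(r+1)}.
\end{equation}
Fix a non-principal ultrafilter $\omega$. A \emph{limit map} is the map $\varphi:\mathbf T_1\times\dots\times\mathbf T_q\to\mathbf Y$ of asymptotic cones induced by a sequence of $L$-non-collapsing maps $f^k:T^q\to Y$, for some base points and scales $\lambda_k\to\infty$. It need not be injective, but it is well behaved on a random flat through any given point.

\begin{lemma}\label{random}
Suppose given finitely many limit maps $\varphi$ on the same cone $\prod_{i=1}^q\mathbf T_i$, a finite subset $S_\varphi$ of the target of each, and finite sets $A_i\subset\mathbf T_i$. Then there are geodesics $\ell_{i,a}:\RR\to\mathbf T_i$ with $\ell_{i,a}(0)=a$, for $a\in A_i$, with the following property. For every $x\in\prod A_i$, put $\iota_x=\prod_i\ell_{i,x_i}$. Then for each $\varphi$,
\begin{enumerate}
\item $\varphi\iota_x$ is a bi-Lipschitz embedding of $\RR^q$;
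\item $\varphi\iota_x(s)\notin S_\varphi$ for $s\ne0$;
\item $\varphi\iota_x$ branches along every hyperplane $\{s_i=t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent the given points by sequences. At stage $k$, choose independent uniformly random geodesics $\ZZ\to T$ passing at time $0$ through the representatives of the points $a\in A_i$. Fix $x$ and $\varphi$, and let $\iota^k=\prod\ell_i^k:\ZZ^q\to T^q$ be the corresponding random flat. Put $c=1/(4M)$, and use the maximum norm on $\ZZ^q$.

Let $s,t\in\ZZ^q$, and choose $i$ with $|s_i-t_i|=|s-t|$. We may assume $|s_i|\ge|t_i|$. Condition on $\ell^k_i(t_i)$ and on the lines in the other coordinates. This determines $\iota^k(t)$, while $\ell_i^k(s_i)$ is uniformly distributed on at least $2^{|s-t|/2}$ vertices. By \eqref{count},
\[\mathbb P\bigl[d(f^k\iota^k(s),f^k\iota^k(t))\le c|s-t|\bigr]\le2^{M-|s-t|/4}.\]
In the same way, for any fixed $y\in Y$,
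\[\mathbb P\bigl[d(f^k\iota^k(s),y)\le c|s|\bigr]\le2^{M-|s|/4}.\]
Restrict to parameters of norm at most $\lambda_k^2$. Consider the first event for $|s-t|\ge\sqrt{\lambda_k}$, and the second for $|s|\ge\sqrt{\lambda_k}$ and $y$ representing a point of $S_\varphi$. Over all $x$ and $\varphi$, the number of events is polynomial in $\lambda_k$. So for large $k$ some choice of lines avoids all of them. The limit lines satisfy (1) and (2).

For (3), keep these lines fixed and choose a uniformly random ray $\rho^k$ starting at $\ell_i^k(\lfloor\lambda_kt\rfloor)$. For $w\in\ZZ^{q-1}$, let $h^k(w,s)$ be the image under $f^k$ of the point with $i$-th coordinate $\rho^k(s)$ and other coordinates $\ell_l^k(w_l)$. For $v\in\ZZ^q$, \eqref{count} gives
\[\mathbb P\bigl[d(h^k(w,s),f^k\iota^k(v))\le cs\bigr]\le2^{M-s/4}.\]
The same union bound gives rays whose limit map $h$ satisfies $d(h(w,s),\varphi\iota_x(\RR^q))\ge cs$.
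\end{proof}

The next lemma is the only place where the CAT(0) condition on cones is used.

\begin{lemma}\label{degree}
Let $\mathbf Y_j$ be an asymptotic cone of $Y_j$, and let $g:\RR^{n_j}\to\mathbf Y_j$ be a bi-Lipschitz embedding. If $g'$ is continuous and at bounded distance from $g$, then $g(0)$ lies in the image of $g'$.
\end{lemma}

\begin{proof}
The geodesics of a bi-Lipschitz equivalent CAT(0) metric give a homotopy from $g$ to $g'$ with uniformly bounded tracks. On the boundary of a large ball $B$ centered at $0$, this homotopy avoids a neighborhood of $g(0)$. Let $K$ be the image of $B\times[0,1]$. For a small neighborhood $V$ of $g(0)$, the maps $g,g':(B,\partial B)\to(K,K\setminus V)$ are homotopic. By Lemma \ref{essential}, $g(0)$ is essential for $g|_B$, and so for $g'|_B$.
\end{proof}

\begin{proposition}\label{cone}
For every limit map $\varphi:\prod_{i=1}^n\mathbf T_i\to\prod\mathbf Y_j$ there is an assignment $\sigma$ such that $\varphi_j$ depends only on the coordinates in $\sigma^{-1}(j)$.
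\end{proposition}

\begin{proof}
There are finitely many assignments, so it suffices to find one that works on a given finite set $A=\prod A_i$. Apply Lemma \ref{random} with $S_\varphi=\prod_j\varphi_j(A)$. For each $x\in A$, Theorem \ref{flat} splits $\varphi\iota_x$ according to an assignment $\sigma_x$. The value $\sigma_x(l)$ is the unique $j$ for which $\varphi_j$ is unbounded on the $l$-th axis of $\iota_x$. If $x,x'$ differ only in coordinate $i$, their $l$-th axes are parallel for $l\ne i$. So $\sigma_x$ and $\sigma_{x'}$ agree off $i$, and hence are equal. Thus $\sigma=\sigma_x$ does not depend on $x$.

Let $x,x'\in A$ agree on $I=\sigma^{-1}(j)$. The restrictions $g,g'$ of $\varphi_j\iota_x,\varphi_j\iota_{x'}$ to $\RR^I$ are bi-Lipschitz embeddings at bounded distance from each other. By Lemma \ref{degree}, $g'(s)=g(0)=\varphi_j(x)$ for some $s\in\RR^I$. The other components of $\varphi\iota_{x'}(s)$ are those of $\varphi(x')$. Hence $\varphi\iota_{x'}(s)\in S_\varphi$, which forces $s=0$. So $\varphi_j(x')=\varphi_j(x)$.
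\end{proof}

\begin{proof}[Proof of Theorem \ref{trees}]
We first obtain a sublinear error. Call $\sigma$ \emph{$\eps$-valid} on a ball of radius $R$ if $d(f_j(u),f_j(u'))\le\eps R$ for all $j$ and all $u,u'$ in the ball which agree on $\sigma^{-1}(j)$. For each $\eps>0$ there is $R_\eps$, independent of $f$, such that every ball of radius at least $R_\eps$ has an $\eps$-valid assignment. Otherwise a sequence of counterexamples, rescaled by their radii, would contradict Proposition \ref{cone}. We take $R_\eps$ to be an integer greater than $2M$.

Let $\eps<1/(4mM)$, and let $R\ge R_\eps$ be an integer. Suppose that $\sigma,\sigma'$ are $\eps$-valid on two balls of radius at most $2R$ which contain $B(x,R)$. For each $i$, at least $2^R$ points of $B(x,R)$ differ from $x$ only in coordinate $i$. By \eqref{count}, one of them, $u$, has $d(f(u),f(x))>R/(2M)$. If $\sigma(i)\ne\sigma'(i)$, then each $j$ differs from one of these two values, and so $d(f(u),f(x))\le2m\eps R$. This is impossible, so $\sigma=\sigma'$.

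Compare $B(x,R)$ with $B(x',R+1)$ for $d(x,x')\le1$. We see that a single assignment $\sigma$ is valid on all large balls, and that it is independent of $\eps$. Hence, for all small $\eps$,
\begin{equation}\label{sublinear}
d(f_j(u),f_j(u'))\le\eps\max\{R_\eps,d(u,u')\}\quad\text{if $u,u'$ agree on }\sigma^{-1}(j).
\end{equation}

Now suppose that no constant $D$ works. Then there are maps $f^k$ with the same $\sigma$, an index $j$, and points $b_k,b_k'\in T^{I^c}$, where $I=\sigma^{-1}(j)$, such that
\[\lambda_k=\sup_{a\in T^I}d\bigl(f_j^k(a,b_k),f_j^k(a,b_k')\bigr)\longrightarrow\infty.\]
Each $\lambda_k$ is finite since $f^k$ is Lipschitz. Choose $a_k$ attaining the supremum up to $1$. Let $\varphi,\varphi'$ be the limit maps of $f^k(\cdot,b_k)$ and $f^k(\cdot,b_k')$ at scale $\lambda_k$, based at $a=(a_k)$. We use the same cone of $Y_j$ for both. The maps $\varphi_j,\varphi_j'$ are at distance at most $1$, with equality at $a$. All other components of $\varphi,\varphi'$ are constant by \eqref{sublinear}.

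Let $p$ be obtained from $\varphi'(a)$ by replacing its $j$-th component with $\varphi_j(a)$. Apply Lemma \ref{random} to both maps and the point $a$, with $S_{\varphi'}=\{p\}$. Then $\varphi_j\iota_a$ is a bi-Lipschitz embedding, so Lemma \ref{degree} gives $s$ with $\varphi'\iota_a(s)=p$. This forces $s=0$, and so $\varphi_j'(a)=\varphi_j(a)$, a contradiction.
\end{proof}

\section{Decomposition of non-collapsing maps}\label{s:main}

Let $E$ be the model flat of $X$. A \emph{chart} is an isometry from $E$ onto a flat which respects Weyl patterns. A \emph{root} is a unit linear form on $E$ whose kernel belongs to the Weyl pattern. A basis $\beta_1,\dots,\beta_r$ of $E^*$ consisting of roots is \emph{tight} if no other root is a non-negative combination of the $\beta_i$. We write $\xi_1,\dots,\xi_r$ for the dual basis.

\begin{lemma}\label{tight}
Every root $\alpha$ belongs to a tight basis.
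\end{lemma}

\begin{proof}
Among the bases of roots containing $\alpha$, take one whose cone contains the fewest roots. Any further root $\gamma$ in this cone has a positive coefficient on some $\beta_i\ne\alpha$. Replacing $\beta_i$ by $\gamma$ gives a smaller cone which omits $\beta_i$, contrary to minimality.
\end{proof}

The next proposition is a version of the embedding theorem of Bensaid and Nguyen \cite{BN}. For symmetric spaces it is an $AN$-map in the sense of \cite{FW}. We include a proof because we need to prescribe the basis. Fix a line $\ell\subset T$.

\begin{proposition}\label{AN}
Let $X$ be an irreducible symmetric space or Euclidean building of rank $r$. There is $L_0$ such that, for every chart $\iota$ and tight basis, there are an $(L_0,L_0)$-quasi-isometric embedding $J:T^r\to X$ and maps $\tau_i:\ell\to\RR$ with $L_0$-dense image satisfying
\[d\Bigl(J(v),\iota\Bigl(\sum\tau_i(v_i)\xi_i\Bigr)\Bigr)\le L_0\qquad(v\in\ell^r).\]
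\end{proposition}

\begin{proof}
\emph{Case 1: $X$ is a symmetric space.} Identify $E$ with a Cartan subspace, so that $\iota(H)=\exp(H)o$. Choose a restricted root $\tilde\beta_i$ positively proportional to $\beta_i$, and a unit vector $N_i$ in its root space. By tightness the $N_i$ commute. So the groups $\exp(\RR N_i)\exp(\RR\xi_i)$ generate their direct product $S$. With a suitable left-invariant metric, each is a hyperbolic plane in which $\exp(\RR\xi_i)$ is a geodesic.

The orbit map $S\to X$ is Lipschitz. Conversely, let $g=u\exp H$ with $u=\exp\sum u_iN_i$, and put $\rho=d(o,go)$. The Iwasawa projection to $E$ is $1$-Lipschitz, so $|H|\le\rho$ and $d(o,uo)\le2\rho$. Thus $\|\Ad u\|\le e^{C\rho}$ for some $C=C(X)$. Since $\Ad(u)\xi_i=\xi_i-u_i\tilde\beta_i(\xi_i)N_i$, we get $\log(1+|u_i|)=O(\rho+1)$. Hence $g$ has length $O(\rho+1)$ in $S$, and the orbit map is a quasi-isometric embedding. Now embed $T$ quasi-isometrically in each hyperbolic plane, with $\ell$ at bounded Hausdorff distance from $\exp(\RR\xi_i)$.

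\emph{Case 2: $X$ is a building.} We use these facts from \cite[Section 4]{KL}. Two flats meet in an intersection of half-spaces defined by roots. Apartments at infinity bound flats. Flats sharing a chamber at infinity share a sector in its direction. Geodesic segments of prescribed types with a common initial point either coincide initially, or form an angle from a fixed finite set of positive numbers.

Let $\mathcal A$ be the set of charts which agree with $\iota$ on some translate of the cone $P=\bigcap\{\beta_i\ge0\}$. Two charts $\kappa,\kappa'\in\mathcal A$ agree on an open set, hence on the whole preimage of $\kappa(E)\cap\kappa'(E)$. By tightness this preimage has the form
\[\bigcap_i\{\beta_i\ge h_i(\kappa,\kappa')\},\qquad h_i(\kappa,\kappa')\in[-\infty,\infty).\]
Clearly $h_i(\kappa,\kappa'')\le\max\{h_i(\kappa,\kappa'),h_i(\kappa',\kappa'')\}$.

We claim that, given $\kappa,\kappa'$ and $i$, there is $\kappa''\in\mathcal A$ with $h_i(\kappa'',\kappa')=-\infty$ and $h_l(\kappa'',\kappa)=-\infty$ for $l\ne i$. For $r=1$ take $\kappa''=\kappa'$. Otherwise choose a Weyl chamber $P'\subset\{\beta_i\le0\}$ with a codimension one face in $P\cap\ker\beta_i$. At infinity, the chamber $\partial\kappa'(P')$ has a panel on the wall of the half-apartment $\partial\kappa\{\beta_i\ge0\}$, and is not contained in that half-apartment. The two therefore lie in a common apartment. The flat it bounds contains $\kappa\{\beta_i\ge t\}$ for some $t$. Let $\kappa''$ be its chart agreeing with $\kappa$ there. This flat also contains a subsector of $\kappa'(P')$, on which $\beta_i$ is unbounded below. This proves the claim.

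Choose a wall $\iota\{\beta_i=t_i\}$. Its parallel set is the product of the wall and a tree. By thickness and cocompactness, this tree contains a copy of $T$ with edges of a length $\delta_i$ depending only on $X$ and $\beta_i$, in which $\ell$ corresponds to $\iota(E)$. Let $\infty$ be the end of $\ell$ where $\beta_i\to+\infty$. Extend $\beta_i|_\ell$ to the height function $\tau_i:T\to\RR$ which increases by $\delta_i$ along each edge towards $\infty$. For each end $\eta\ne\infty$, the line from $\eta$ to $\infty$ gives a chart $\kappa^i_\eta\in\mathcal A$. The number $h_i(\kappa^i_\eta,\kappa^i_{\eta'})$ is the height at which the two lines merge.

Given ends $\eta=(\eta_1,\dots,\eta_r)$, apply the claim $r$ times to get $\kappa_\eta\in\mathcal A$ with $h_i(\kappa_\eta,\kappa^i_{\eta_i})=-\infty$ for all $i$. Then $h_i(\kappa_\eta,\kappa_{\eta'})$ is the merging height of $\eta_i$ and $\eta_i'$. Define
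\[J(v)=\kappa_\eta\Bigl(\sum\tau_i(v_i)\xi_i\Bigr),\]
where $\eta_i$ is any end below $v_i$. This does not depend on the choice of ends. On $\ell^r$ we can take $\kappa_\eta=\iota$.

Write $J(v)=\kappa(e)$ and $J(v')=\kappa'(e')$ in this way, and put $p=\max_i(h_i(\kappa,\kappa')-\beta_i(e))^+$. Then $d(v,v')$ is comparable to $|e-e'|+p$. Let $\xi=\sum\xi_i$. The rays $\kappa(e+s\xi)$ and $\kappa'(e+s\xi)$, $s\ge0$, merge exactly at $s=p$. The lower bound on angles and CAT(0) comparison show that $d(\kappa(e),\kappa'(e))$ is comparable to $p$. Also $|e-e'|\le d(\kappa(e),\kappa'(e'))$, because $s\mapsto d(\kappa(e+s\xi),\kappa'(e'+s\xi))$ is convex and eventually equals $|e-e'|$. By the triangle inequality, $d(J(v),J(v'))$ is comparable to $|e-e'|+p$. All constants depend only on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $X=\prod X_a$ with $X_a$ irreducible, $E=\bigoplus E_a$ and $n=\rank X$. Fix a flat $F$ with a product chart $\iota$, and choose a tight basis for each factor. Proposition \ref{AN} gives a quasi-isometric embedding $J:T^n\to X$, and Theorem \ref{trees} gives an assignment $\sigma$ for $fJ$. Let $R_j\subset E^*$ be the span of the $\beta_i$ with $\sigma(i)=j$. Then $E^*=\bigoplus R_j$ and $\dim R_j=\rank Y_j$. For some $D_1=D_1(L,X,Y)$,
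\begin{equation}\label{onflat}
d(f_j\iota(e),f_j\iota(e'))\le D_1\quad\text{whenever $R_j$ annihilates }e-e'.
\end{equation}

The spaces $R_j$ do not depend on the bases. To see this, write $v\in E$ as $\sum v_j$, with $v_j$ in the span of the $\xi_i$ with $\sigma(i)=j$. By \eqref{onflat}, $f_j\iota(tv)$ stays close to $f_j\iota(tv_j)$, and all other components of $f\iota(tv_j)$ are bounded. A non-collapsing map is unbounded on every ray. So $R_j$ annihilates $v$ if and only if $f_j\iota$ is bounded on the ray spanned by $v$.

By Lemma \ref{tight}, every root now lies in some $R_j$. Suppose $\alpha\in R_j$ and $\beta\in R_l$ are roots with $j\ne l$. The reflected root $\beta-2\langle\alpha,\beta\rangle\alpha$ must also lie in one summand, so $\langle\alpha,\beta\rangle=0$. By irreducibility, all roots of $X_a$ lie in a single $R_j$. Denote this index by $j_F(a)$.

The index $j_F(a)$ is the only $j$ for which $f_j$ is unbounded on a given ray of $F$ with direction in $E_a$. Two flats sharing a chamber at infinity contain asymptotic rays of this kind, so they give the same index. Any two chambers at infinity lie in the boundary of a common flat. Hence $j_F(a)$ is independent of $F$.

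Let $X_j'$ be the product of the $X_a$ with index $j$. Its rank is $\dim R_j$, which proves (1). Any two points lie in a flat, so \eqref{onflat} shows that $f_j$ changes by at most $D_1$ when the $X_j'$-coordinate is fixed. Define $\bar f_j$ by restricting $f_j$ to one slice parallel to $X_j'$. This gives (3). On that slice all other components of $f$ are bounded, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{groups}]
By non-amenability there is $R\ge1$ such that the $R$-neighborhood of every finite set $A$ of vertices of $X_i$ has at least $4|A|$ vertices. Hall's marriage theorem gives four injections $a,b,c,c'$ of the vertex set into itself, with disjoint images and displacement at most $R$.

Take a non-degenerate geodesic segment in $X_i$. Attach one rooted binary tree by an edge to each interior vertex, and two to each endpoint. The result is $T$. Map the roots attached to $p$ to $c(p)$ and, if there is a second, to $c'(p)$. If a vertex of a binary tree maps to $z$, map its children to $a(z)$ and $b(z)$. We obtain an $R$-Lipschitz map $T\to X_i$ which is at most two-to-one and whose image contains the vertices of the segment.

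Products $J:T^n\to X$ of such maps are uniformly non-collapsing, and any two vertices of $X$ lie in the image of one. Theorem \ref{trees} applies to each $fJ$ with the same $D$. Changing the $i$-th factor of $J$ moves each slice in another direction by a bounded amount. So the assignment is unchanged off $i$, and hence unchanged. It is therefore independent of $J$, and we conclude as above.
\end{proof}

\section{Rigidity of non-collapsing maps}\label{s:rigid}

Let $X,Y$ be as in Theorem \ref{rigid}, and let $f:X\to Y$ be $L$-non-collapsing. To estimate the distance between the images of two points, we take a random flat through both. In the limit, $f$ is locally a homothety on this flat outside a compact set, and on two sectors based at the given points. The triangle inequality then gives the estimate.

Let $G$ be the identity component of the isometry group of $X$ in the symmetric case, and the group of rational points of the simply connected group in the building case. It is unimodular and acts properly and cocompactly. Let $\mu$ be a Haar measure. After a bounded change, we may assume that $f$ is constant on the pieces of a countable Borel partition.

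\begin{lemma}\label{rootmeasure}
There are $M,c_0>0$ such that, for each chart $\iota$, root $\alpha$ and $t\in\RR$, there is a probability measure $\nu$ on $G$ with the following properties. Elements of its support move each point of $\iota\{\alpha\le t\}$ by at most $1$. For all $g\in G$, $y\in Y$, $r\ge0$ and $z$ with $\alpha(z)=t+s\ge t$,
\begin{equation}\label{spread}
\nu\{u:d(f(gu\iota(z)),y)\le r\}\le2^{M(r+1)-c_0s}.
\end{equation}
\end{lemma}

\begin{proof}
Since $X$ is proper, cocompact and geodesic, $f^{-1}(B(y,r))$ is covered by $2^{O(r+1)}$ unit balls. It is enough to show that $u\iota(z)$ lies in a given unit ball with probability $O(2^{-c_0s})$.

In the symmetric case, write $\iota(z)=\exp(z)o$. Let $N$ be a unit vector in the root space of a restricted root $-b\alpha$, with $b>0$. The element $\exp(\tau N)$ moves $\iota(z)$ by $\delta(|\tau|e^{b\alpha(z)})$, where $\delta(\tau)=d(o,\exp(\tau N)o)$. This function is continuous, vanishes at $0$ and tends to infinity. Choose $\tau_0>0$ with $\delta\le1$ on $[0,\tau_0]$, and take $\tau$ uniformly in $[0,\tau_0e^{-bt}]$. Two parameters sending $\iota(z)$ into the same unit ball differ by $O(e^{-b(t+s)})$, as required.

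In the building case, take the Haar probability measure on the pointwise stabilizer of the smallest half-apartment containing $\iota\{\alpha\le t\}$. This compact group is transitive on the apartments containing the half-apartment. By thickness, the orbit of $\iota(z)$ has at least $2^{c_0s-O(1)}$ points. By local finiteness, a unit ball contains boundedly many of them.
\end{proof}

Put $c=c_0/(2M)$. Fix a unit vector $e$ in an open Weyl chamber $P\subset E$, charts $\iota_k$, and scales $\lambda_k\to\infty$. Write $x_k=\iota_k(0)$ and $y_k=\iota_k(\lambda_ke)$. The cone $\mathbf Y$ based at $(f(x_k))$ is a Euclidean building with the Weyl pattern of $Y$ \cite[Section 5]{KL}. For $v,z\in E$, define
\[s(v,z)=\max_{\alpha}\bigl(\alpha(z)-\max\{\alpha(v),0,\alpha(e)\}\bigr),\]
where $\alpha$ runs over the roots.

\begin{lemma}\label{twopoint}
There is a Lipschitz map $\psi:E\to\mathbf Y$ such that
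\begin{enumerate}
\item $\psi(0)=(f(x_k))$ and $\psi(e)=(f(y_k))$;
\item $d(\psi(v),\psi(z))\ge c\,s(v,z)$ for all $v,z$;
\item $\psi$ branches along $\{\alpha=t\}$ for every root $\alpha$ and every $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $k$, let $G_\rho$ be the set of elements moving both $x_k$ and $y_k$ by at most $\rho$. Then $0<\mu(G_1)<\infty$. Partition $B(x_k,2)$ and $B(y_k,2)$ into boundedly many sets of diameter at most $1$. If $g,g'\in G_2$ send $x_k$ into the same piece and $y_k$ into the same piece, then $g^{-1}g'\in G_1$. So $\mu(G_2)\le C\mu(G_1)$, with $C$ independent of $k$.

Fix $v,z$ with $s=s(v,z)>0$, and put $v_k=\iota_k(\lambda_kv)$ and $z_k=\iota_k(\lambda_kz)$. Let
\[\mathcal B=\{g\in G_1:d(f(gv_k),f(gz_k))\le c\lambda_ks\}.\]
Take $\nu$ from Lemma \ref{rootmeasure} for $\iota_k$, a root $\alpha$ realizing $s$, and $t=\lambda_k\max\{\alpha(v),0,\alpha(e)\}$. Each $u$ in its support moves $x_k,y_k,v_k$ by at most $1$. Hence $\mathcal Bu^{-1}\subset G_2$, and $gu\in\mathcal B$ implies $d(f(guz_k),f(gv_k))\le c\lambda_ks+2L$. By unimodularity, Fubini's theorem and \eqref{spread},
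\[\mu(\mathcal B)=\int_{G_2}\nu\{u:gu\in\mathcal B\}\,d\mu(g)\le C\,2^{M(2L+1)-c_0\lambda_ks/2}\mu(G_1).\]

Thus $\mu(\mathcal B)/\mu(G_1)\to0$. Enumerate a countable dense set of pairs with $s(v,z)>0$. Choose $g_k\in G_1$ outside the sets $\mathcal B$ of the first $N_k$ pairs, where $N_k\to\infty$ sufficiently slowly. Then $\psi(z)=(f(g_k\iota_k(\lambda_kz)))$ satisfies (1), and by continuity (2).

For (3), use the measure $\nu$ associated to $\iota_k$, $\alpha$ and $\lambda_kt$. By \eqref{spread} and the same diagonal choice, there are $u_k$ in its support such that $\psi'(z)=(f(g_ku_k\iota_k(\lambda_kz)))$ satisfies $d(\psi'(z),\psi(v))\ge c(\alpha(z)-t)$ for all $v,z$. Since $\psi'=\psi$ on $\{\alpha\le t\}$, this gives the branching.
\end{proof}

We need the structure of support sets from \cite[Section 6.2]{KL}. Let $B$ be a closed $n$-ball and $\theta:B\to\mathbf Y$ a continuous map. Let $\supp\theta$ be the set of $p\notin\theta(\partial B)$ at which $\theta_*[B]$ is non-zero in the singular homology group $H_n(\mathbf Y,\mathbf Y\setminus p)$. This set lies in $\theta(B)$ and is closed in $\mathbf Y\setminus\theta(\partial B)$. Near each of its points $p$, it is a finite union of Weyl sectors with tip $p$. If $\theta$ is an embedding, then $\supp\theta$ is the image of the interior of $B$.

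The following lemma is a local form of the argument of Fisher and Whyte \cite{FW}, with branching in place of injectivity on other flats.

\begin{lemma}\label{homothety}
If $\psi$ is bi-Lipschitz near $z_0$, then on some ball about $z_0$ it multiplies all distances by a constant.
\end{lemma}

\begin{proof}
Let $B$ be a closed ball about $z_0$ on which $\psi$ is bi-Lipschitz. Near $\psi(z_0)$, the set $\psi(B)$ is a finite union of sectors, any two of which lie in a common flat and meet in a common face. As $\psi(B)$ is a manifold there, each codimension one face belongs to exactly two sectors. Take a small open ball $B'$ about $z_0$, and let $\Sigma\subset B'$ be the preimage of the faces of codimension at least two. Then $\Sigma$ is closed, of Hausdorff dimension at most $n-2$, and $\psi$ maps a neighborhood of each point of $B'\setminus\Sigma$ into a flat.

Let $z\in B'\setminus\Sigma$ be a point of differentiability, and put $p=\psi(z)$. By invariance of domain, $\psi(B)$ agrees near $p$ with a flat $A$. Let $H=\{\alpha\le\alpha(z)\}$ for a root $\alpha$. Define $\theta$ to be $\psi$ on $B\cap H$ and a branching map on the rest of $B$. By excision, $\supp\theta$ contains the images of interior points of $B\cap H$. So $\psi(B\cap H)$ agrees near $p$ with $A\cap\supp\theta$, which is locally a union of faces of sectors of $A$ with tip $p$. Its frontier in $A$ therefore lies locally in the Weyl hyperplanes through $p$. Hence $D\psi(z)$ sends $\ker\alpha$ onto a Weyl hyperplane. It is a pattern embedding, and so is conformal.

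A bi-Lipschitz map between Euclidean domains with almost everywhere conformal derivative is smooth. This is classical for $n=2$, and is the Gehring--Reshetnyak form of Liouville's theorem for $n\ge3$; see \cite{IM}. Only finitely many orthogonal maps are pattern embeddings. So locally on $B'\setminus\Sigma$ we have $D\psi=\lambda(z)O$ with $O$ a fixed orthogonal map. Since $n\ge2$, equality of mixed partial derivatives makes $\lambda$ locally constant. It is then constant on the connected set $B'\setminus\Sigma$.

Segments missing $\Sigma$ map to local geodesics of speed $\lambda$, which are geodesics because $\mathbf Y$ is CAT(0). Such segments are dense among the segments in $B'$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Call $z\in E$ \emph{good} if the roots with $\alpha(z)>\max\{0,\alpha(e)\}$ span $E^*$. For $v,v'$ near a good point and each such root, we have $\max\{s(v,v'),s(v',v)\}\ge|\alpha(v-v')|$. So $\psi$ is bi-Lipschitz near every good point.

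The points of $e+P$ and of $-P$ are good. So are all points outside some ball $B(0,R)$. Indeed, for a unit vector $u$, let $V$ be the span of the roots not vanishing on $u$. The reflection in a root $\beta$ preserves $V$, since either $\beta\in V$ or the reflection fixes $u$. By irreducibility, $V=E^*$. By compactness there is $\delta>0$ such that, for every unit $u$, the roots with $\alpha(u)>\delta$ span $E^*$. We can take $R=1/\delta$.

The open set $\Omega=(e+P)\cup(-P)\cup\{|z|>R\}$ is connected, because $n\ge2$. By Lemma \ref{homothety}, there is one constant $\lambda$ such that $\psi$ maps all segments in $\Omega$ to geodesics of speed $\lambda$. Apply Lemma \ref{twopoint}(2) to a short segment in $e+P$ orthogonal to a Weyl hyperplane. This gives $\lambda\ge c$.

Choose $w\perp e$ with $|w|>R$, and put $p_t=(t+1)e+w$ and $q_t=-te+w$. For large $t$, the segments $(e,p_t]$, $(0,q_t]$ and $[q_t,p_t]$ lie in $\Omega$. Hence
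\[d(\psi(0),\psi(e))\ge\lambda\Bigl(2t+1-2\sqrt{t^2+|w|^2}\Bigr).\]
Letting $t\to\infty$, we obtain
\begin{equation}\label{lower}
\lim_\omega\frac{d(f\iota_k(0),f\iota_k(\lambda_ke))}{\lambda_k}\ge c.
\end{equation}
The constant $c$ does not depend on $e$, and the left side is Lipschitz in $e$. So \eqref{lower} holds for all unit vectors $e$.

If $f$ were not a quasi-isometric embedding, there would be pairs of points at distance $\lambda_k\to\infty$ whose images are at distance $o(\lambda_k)$. Write them as $\iota_k(0)$ and $\iota_k(\lambda_ke_k)$. Then $e=\lim_\omega e_k$ contradicts \eqref{lower}. The remaining assertions follow from \cite[Theorem 1.8]{FW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sametype}]
Since $X$ and $Y$ have equally many factors, each $X_j'$ in Theorem \ref{main} is irreducible. By the last assertion of Theorem \ref{rigid}, the pattern of $X_j'$ embeds in that of $Y_j$. The total numbers of hyperplanes agree, so every such embedding is a bijection on hyperplanes.

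Such an embedding induces an isomorphism of Coxeter complexes. This isomorphism is also induced by an isometry, since the dihedral angles are determined combinatorially. Composing with the inverse isometry gives a linear map which preserves each hyperplane, so every root is an eigenvector of its dual. By the reflection argument in the proof of Theorem \ref{main}, there is only one eigenspace. Thus all these pattern embeddings are conformal, and Theorem \ref{rigid} applies to each $\bar f_j$.
\end{proof}

\section{Non-product embeddings}

The diagonal map $T\to T\times T$ shows that Theorem \ref{main} needs the equality of ranks. The other two assumptions on the target cannot be dropped either.

\begin{example}
The growth assumption is needed for coarse embeddings. The space $T\times T$, with the square root of its $\ell^1$ metric, embeds isometrically in Hilbert space. Hilbert space is a horosphere in the infinite-dimensional real hyperbolic space $H^\infty$, which is admissible of rank one. We obtain a coarse embedding $g:T\times T\to H^\infty$. The coarse embedding $(g,g):T\times T\to H^\infty\times H^\infty$ is not close to a product map.
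\end{example}

\begin{example}
Dimension bounds without admissibility do not suffice, even for quasi-isometric embeddings. Let $T'$ be $T$ with the metric $\log(1+d)$. Its asymptotic cones are ultrametric, so compact subsets of the cones of $Y_1=T\times T'$ have dimension at most one. The map $(x,y)\mapsto((x,y),y)$ is a quasi-isometric embedding $T\times T\to Y_1\times T$ which is not close to a product map.
\end{example}

Finally, rank one factor maps can be distorted. Lifting a fiber of a closed fibered hyperbolic $3$-manifold gives a coarse embedding $H^2\to H^3$ which is not quasi-isometric. Products of such maps fall under Theorem \ref{main}, and they show that rank one factors must be excluded from Corollary \ref{sametype}.

\end{document}
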